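# Polynomial multiplication in O(n log n) operations over every ring, and in time below n log n over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two polynomials of degree less than $n$ over an arbitrary ring can be multiplied with $O(n\log n)$ ring operations. This removes the factor $\log\log n$ from the bounds of Schönhage–Strassen and Cantor–Kaltofen. We also show that, over each fixed finite field, a multitape Turing machine can multiply them in time $O(n(\log n)^{1-\delta})$ for some $\delta>0$. In that model even $O(n\log n)$ was known only under an unproved hypothesis on primes.

## 1. Introduction

### Previous results

**Arbitrary rings.** Schönhage and Strassen [SS], Schönhage [Sch], and in full generality Cantor and Kaltofen [CK], multiply polynomials of degree less than $n$ with $O(n\log n\log\log n)$ ring operations. The FFT gives $O(n\log n)$ when the ring has suitable roots of unity. It is a long-standing question whether $O(n\log n)$ holds without them, for instance over $\mathbb Q$ or $\mathbb Z$. Pospelov [Po] showed that a natural class of DFT-based algorithms cannot improve on Schönhage–Strassen over $\mathbb Q$.

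**Finite fields on Turing machines.** Over a fixed finite field, Harvey, van der Hoeven and Lecerf [HHL] obtained time $O(n\log n\,8^{\log^*n})$. Harvey and van der Hoeven improved this to $O(n\log n\,4^{\log^*n})$ [HH1]. They reached $O(n\log n)$ under a hypothesis on the least prime in an arithmetic progression [HH3].

**Developments in 2026.** OpenAI multiplied integers in time $O(n(\log n)^{1-\kappa})$ for some $\kappa>0$ [O1], and obtained a similar bound for Fourier transforms and convolution over $\mathbb C$ [O2]. Circuits of size $n(\log n)^{1/2+o(1)}$ are now known for Kronecker powers over every field and for convolution over $\mathbb F_2$. See Tomar [To] and Chen [Ch, Appendix A]. These bounds rest on a preprint (reference 81 of [To]) that I know only at second hand.

As stated in those papers, these results settle neither problem.

* The convolution algorithms use roots of unity of large order in extensions of very small degree. Such roots do not exist over $\mathbb Q$.
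* Circuit bounds do not charge for moving data on tapes.
* The standard reduction from $\mathbb F_2[x]$ to integers loses a factor $\log n$.

To my knowledge, [CK] and [HH1] remain the best unconditional bounds for the two problems.

### New results

A *circuit* over a commutative ring $\Lambda$ has gates $\alpha u+\beta v$, with $\alpha,\beta\in\Lambda$, and gates $uv$. It is *linear* if it has no product gates. It is *bilinear* if it computes linear forms in each of its two arguments, multiplies forms of the first kind by forms of the second, and combines the products linearly. A bilinear circuit over $\mathbb Z$ is valid over every ring, commutative or not.

**Theorem A.** The product of two polynomials of degree less than $n$ has a bilinear circuit over $\mathbb Z$ of size $O(n\log n)$. Over any ring with identity, it can be computed with $O(n\log n)$ additions, subtractions and multiplications, starting from the coefficients and $1$. The implied constants are absolute.

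**Theorem B.** For every finite field $\mathbb F_q$ there are $\delta>0$ and a deterministic multitape Turing machine that multiplies two polynomials of degree less than $n$ over $\mathbb F_q$ in time $O(n(\log n)^{1-\delta})$.

The constants are enormous. I do not obtain $o(n\log n)$ over $\mathbb Q$, and Theorem B is not uniform in $q$.

### Method and credit

Our method resembles the encoder of Narayanan and Weidner [NW] for codes on the Garcia–Stichtenoth tower. They replace the natural function space by the span of *products of shifts* of functions from a low level of the tower. The resulting loss only adds up over the factors. In return, evaluation becomes a blockwise Kronecker product of small maps, to which a fast batch algorithm applies.

We make a similar trade, with the shifts $f(u)\mapsto f(u^{r/p})$ for primes $p\mid r$. No algebraic geometry is involved, and in this setting the factorisation is Good's [Go].

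* For Theorem A, products of shifts represent a tower of cyclotomic rings, with a redundancy governed by $\sum 1/p$. We run a recursion in the style of Nussbaumer [Nu] along this tower. It has about $\log\log n$ levels, so it cannot afford to lose a constant factor per level. We arrange that the losses are summable.
* For Theorem B, we pad coprime axes to one common length at bounded total loss. An exact identity (Lemma 9) replaces the Gaussian resampling of [HH2, O1], which is unavailable over finite fields.

The batch algorithm in [NW] is fast matrix multiplication. Ours is the finite network of [O1, O2], which Section 2 recasts and extends from the prime 2 to every prime. The use of borrowed workspace and synchronised layers follows [BCKLS, O2], and Lemma 7 is essentially due to [O1]. We prove the versions we need, so no result from 2026 is assumed.

## 2. The network

**Lemma 1.** Let $\ell$ be a prime, and let $(\Lambda,\mathbb F)$ be $(\mathbb Z[1/\ell],\mathbb F_\ell)$ or $(\mathbb F_\ell,\mathbb Q)$. There are integers $m\ge2$ and $W$, and a finite program on $W$ registers with two kinds of instruction:

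* apply an invertible matrix over $\Lambda$ to the tuple of registers;
* *call* $\Phi(M)$ on one register, where $M$ is an $m\times m$ matrix over $\mathbb F$.

The ranks of the called matrices sum to $\rho_0W$ with $\rho_0<m$. If the registers hold elements of a $\Lambda$-module $V$, and $\Phi$ is a homomorphism from the additive group of matrices to $\operatorname{Aut}_\Lambda(V)$, then the program applies $\Phi(I)$ to every register. When $\mathbb F=\mathbb Q$, it suffices that $\Phi$ be defined on matrices over $\mathbb Z[1/\ell]$.

*Proof.* **Two matrices.** As in Frankl–Wilson [FW], let $S,T$ range over the $v=\binom H{\ell+1}$ subsets of size $\ell+1$ of an $H$-element set. Consider the symmetric matrices with entries

$$|S\cap T|\in\mathbb F_\ell\qquad\text{and}\qquad \frac1\ell\binom{|S\cap T|-1}{\ell-1}\in\mathbb Z[1/\ell].$$

Both have ones on the diagonal. Off the diagonal, the first vanishes when $|S\cap T|\in\{0,\ell\}$, and the second vanishes in all other cases.

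The first matrix factors through dimension $H$. The second factors through dimension $\sum_{i<\ell}\binom Hi$, because $\binom{x-1}{\ell-1}=\sum_{i<\ell}(-1)^{\ell-1-i}\binom xi$ and $\binom{|S\cap T|}i$ counts common $i$-subsets.

Call the matrix over $\Lambda$ $A$, and call the other $B$. Write $A=A'A''$ with inner dimension $a$. Write $B_{ST}=\beta_S\gamma_T$ with rows $\beta_S$ and columns $\gamma_T$ of length $b$. Since $ab=O(H^\ell)$, we can fix $H$ with $v>6ab$.

The matrices $P_T=\gamma_T\beta_T$ are idempotents of rank one. Call $(S,T)$ an *edge* if $S\ne T$ and $A_{ST}\neq0$. On an edge $B_{ST}=0$, so $P_SP_T=P_TP_S=0$.

**A gadget.** Let $\psi$ be a homomorphism from $b\times b$ matrices to $\operatorname{Aut}_\Lambda(V)$. Take data registers $x_T,y_T$, auxiliary registers $z_{ST}$ for the edges, and auxiliary registers $c_1,\dots,c_a$.

A register *in frame $M$* with *logical value* $w$ holds $\psi(M)w$. A call to $\psi(M'-M)$ changes its frame to $M'$ and preserves its logical value. Linear operations among registers in a common frame act in the same way on their logical values.

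Declare $x_T$ to be initially in frame $P_T$, and all other registers in frame $0$. Perform the following steps, each time first moving the registers involved to the stated frame. Sums run over edges.

| Step | Operation | Frame |
|---|---|---|
| 1 | $y_S\mathrel{+}=\sum_TA_{ST}z_{ST}-(A'c)_S$ | $0$ |
| 2 | $z_{ST}\mathrel{+}=x_T$ | $P_T$ |
| 3 | $c\mathrel{+}=A''x$ | $I$ |
| 4 | $y\mathrel{+}=A'c$ | $0$ |
| 5 | $y_S\mathrel{-}=\sum_TA_{ST}z_{ST}$ | $I-P_S$ |
| 6 | $c\mathrel{-}=A''x$ and $z_{ST}\mathrel{-}=x_T$ | $I$ |

Logically, $y_S$ gains $(Ax)_S-\sum_{T\ne S}A_{ST}x_T=x_S$, and all other values are restored. The frames and the total ranks of the calls are as follows.

* $x_T$ moves $P_T\to I$, and $y_S$ moves $0\to I-P_S$. Each uses rank $b-1$.
* $z_{ST}$ moves $0\to P_T\to I-P_S\to I$. It uses rank $1+(b-2)+1=b$.
* $c_i$ moves $0\to I\to0\to I$. It uses rank $3b$.

On the actual contents, the gadget therefore applies $\psi(I)$ to each auxiliary register and performs

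$$(x_T,y_T)\mapsto\psi(I-P_T)\,\bigl(x_T,\ y_T+\psi(-P_T)x_T\bigr).$$

Now replace $\psi(M)$ by $\psi(-M)$ and invert the whole program. This *reverse gadget* uses the same ranks. Its effect is the same, except that $+\psi(-P_T)x_T$ becomes $-\psi(P_T)x_T$.

**Three stages.** Put $m=b^3$. Take a data pair $(x,y)$ for each triple $(T_1,T_2,T_3)$. For this pair put $P=P_{T_1}\otimes P_{T_2}\otimes P_{T_3}$ and $\phi=\Phi(P)$.

In stage $i\in\{1,2,3\}$, run one gadget along the index $T_i$ for each value of the other two indices. Each gadget has its own auxiliary registers. Its $\psi(M)$ is $\Phi$ applied to $P$ with the $i$th factor replaced by $M$. In stage 2, use the reverse gadget with the roles of $x$ and $y$ exchanged.

Each pair undergoes $y\mathrel{+}=\phi^{-1}x$, then $x\mathrel{-}=\phi y$, then $y\mathrel{+}=\phi^{-1}x$. These send $(x,y)$ to $(-\phi y,\phi^{-1}x)$. Both registers are also multiplied by $\Phi(E_1+E_2+E_3)$, where $E_i$ is $P$ with its $i$th factor replaced by $I-P_{T_i}$.

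The idempotents $P,E_1,E_2,E_3$ are mutually orthogonal. Call $\Phi(I-P-\sum E_i)$ on both registers. Each has now used total rank $m-1$, and they hold $(-\Phi(I)y,\ \Phi(I-2P)x)$. Call $\Phi(2P)$ on the second, exchange them, and correct the sign.

Each auxiliary register has received $\Phi(E)$ for an idempotent $E$ of rank $b$. Call $\Phi(I-E)$ on it.

Every register has now received $\Phi(I)$. Compared with rank $m$ per register, each of the $v^3$ pairs saves at least $1$, and each of the $3v^2a$ registers $c_i$ loses $2b$. The total rank is at most $Wm-v^2(v-6ab)<Wm$. ∎

For a given network, fix $\rho$ with $\max(1,\rho_0)<\rho<m$, and put

$$\theta=\log_m\rho<1,\qquad \tau=(1+\theta)/2<1.$$

Each called matrix can be written as

$$M=g\,\Pi\,h,\tag{1}$$

where $g,h$ are invertible and lower triangular, and $\Pi$ is a partial permutation matrix with $\operatorname{rank}M$ ones. To see this, pivot on the rightmost nonzero entry of the top nonzero row, clear its row and column, and repeat.

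Call $t\ge2$ *admissible* in the following cases. If $\mathbb F=\mathbb F_\ell$, we require $t=\ell$. If $\mathbb F=\mathbb Q$, we require $t$ to be coprime to $D_0$, the product of $\ell$ and the denominators in all the matrices $g^{\pm1},h^{\pm1}$.

### Application to Fourier transforms

Let $t$ be admissible. Work in a commutative $\Lambda$-algebra containing $1/t$ and a principal $t$th root of unity $\omega$. Write $F_t=(\omega^{ab})_{a,b}$.

On arrays indexed by $(a,b)\in(\mathbb Z/t)^m\times(\mathbb Z/t)^m$, let $\Phi_1(M)$ be the operator that multiplies the character $\omega^{\xi\cdot a+\eta\cdot b}$ by $\omega^{\xi^{\mathsf T}M\eta}$. This is a homomorphism in $M$. We have $\Phi_1(I)=C^{\otimes m}$, where $C$ is the $t^2\times t^2$ matrix with entries

$$t^{-1}\omega^{-(a-a')(b-b')}=t^{-1}\omega^{-ab}\,\omega^{ab'+a'b}\,\omega^{-a'b'}.\tag{2}$$

Thus $C$ equals $F_t\otimes F_t$ up to invertible diagonal factors and an exchange of the two axes.

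By (1), the index substitution $(a,b)\mapsto(ga,h^{\mathsf T}b)$ conjugates $\Phi_1(M)$ to $\Phi_1(\Pi)$. The latter applies $C$ to $\operatorname{rank}M$ disjoint pairs of axes. Lemma 1 with $\Phi=\Phi_1^{\otimes f}$ gives the following.

**(★)** One can apply $C^{\otimes mf}$ to $W$ arrays using $\rho_0W$ applications of $C^{\otimes f}$, each along $2f$ axes of a single array. The other work consists of $O(1)$ fixed linear operations on the tuple of arrays, and $O(f)$ fixed triangular substitutions, each on $m$ indices.

## 3. Proof of Theorem A

We construct two circuits and combine them at the end.

* For $\ell=2$, let $\mathcal P$ be the set of primes $\equiv1\pmod4$.
* For $\ell=3$, let $\mathcal P$ be the set of primes $\equiv3\pmod 4$.

In this section $\Lambda=\mathbb Z[1/\ell,\ 1/p:p\in\mathcal P]$. No prime is inverted in both cases. We use the network for $(\mathbb Z[1/\ell],\mathbb F_\ell)$. Permuting the entries of an array is free in a circuit.

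### 3.1 Kronecker products of layers

**Lemma 2.** Let $E=I+e_0e_1^{\mathsf T}$ be the elementary $\ell\times\ell$ matrix. For $k\geq 1$, the matrix $E^{\otimes k}$ has a linear circuit over $\Lambda$ with $O(k^\theta)$ gates per array entry.

*Proof.* Let $\mathcal O$ be the quotient of $\Lambda[\omega,z]$ by the relations

$$1+\omega+\dots+\omega^{\ell-1}=0,\qquad z(z-1)(z-1+\ell)\bigl(z^2+(\ell-2)z+1\bigr)=1.$$

The four factors in the second relation are units. Also $\mathcal O$ is a free $\Lambda$-module of finite rank with a basis containing $1$. So it suffices to construct circuits over $\mathcal O$.

Take $t=\ell$, and let $c(k)$ be the cost per entry of $C^{\otimes k}$. Fix $\kappa$ with $\rho_0(1+W\ell^{-2\kappa})\le\rho$. For large $k$, write $k=mf+k_0$ with $\kappa\le k_0<\kappa+m$, and apply $k_0$ factors directly. There remain $\ell^{2k_0}$ independent instances of $C^{\otimes mf}$. Pad their number to a multiple of $W$ and use (★). This gives $c(k)\le\rho\,c(f)+O(1)$, so $c(k)=O(k^\theta)$.

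By (2), the same bound holds for the Kronecker powers of $F=F_\ell$, and hence of $F^{-1}$. A Kronecker power of a diagonal matrix costs one gate per entry. It remains to write $E$ as a fixed product of diagonal matrices and copies of $F^{\pm1}$.

The matrix $Z=F^{-1}\operatorname{diag}(z-1+\ell,z-1,\dots,z-1)F$ has $z$ on the diagonal and $1$ elsewhere. Put $X=F^{-1}\operatorname{diag}(z^{-1},1,\dots,1)Z$. Then $Xe_0=e_0$, and $X_{01}=(z^{-1}+z+\ell-2)/\ell$ is a unit.

Let $D_j$ be the diagonal matrix that multiplies coordinate $j$ by $z$, and put $w=(0,X_{01},\dots,X_{0,\ell-1})$. Then

$$Y:=X^{-1}D_0XD_0^{-1}=I+(z-1)e_0w,$$

$$D_1^{-1}YD_1Y^{-1}=I+(z-1)^2X_{01}\,e_0e_1^{\mathsf T}.$$

A diagonal conjugation turns the last matrix into $E$. ∎

A *layer* on $\Lambda^n$ is either a monomial matrix, or a set of at most $n/3$ updates $x_i\mathrel{+}=\pm x_j$ on disjoint pairs of coordinates. Up to monomial factors, a layer is a direct sum of copies of $E$ and of the $1\times1$ identity. A Kronecker product of $d$ layers is therefore, up to monomial factors, a direct sum of matrices $E^{\otimes k}$ with $k\le d$. Hence

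$$\text{a Kronecker product of $d$ layers costs $O(d^\theta)$ gates per entry.}\tag{3}$$

### 3.2 Evaluation in a basis of products of shifts

Let $r$ be a squarefree product of primes in $\mathcal P$. Put $G_r=\Lambda[u]/(u^r-1)$, and $u_p=u^{r/p}$ for primes $p\mid r$. By the Chinese remainder theorem, the products $\prod_pu_p^{i_p}$ with $0\le i_p<p$ are the monomial basis of $G_r$ in a different order. Thus $G_r=\bigotimes_{p\mid r}G_p$.

Let $I_r$ be the ideal generated by the idempotents

$$e_p=(1+u_p+\dots+u_p^{p-1})/p.$$

We compute in the cyclotomic ring $G_r/I_r$, but store arbitrary representatives in $G_r$ and never reduce them.

Define $\mathcal F_r:G_r^r\to G_r^r$ by $(\mathcal F_rx)_a=\sum_ju^{aj}x_j$. Let $\bar{\mathcal F}_r$ be $\mathcal F_r$ followed by the permutation $a\mapsto-a$. Writing $j\equiv\sum_pj_p\,r/p\pmod r$ gives $u^{aj}=\prod_pu_p^{(a\bmod p)j_p}$. So, up to permutations, $\mathcal F_r=\bigotimes_{p\mid r}\mathcal F_p$. Summing geometric series in each factor gives

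$$\bar{\mathcal F}_r\mathcal F_r=\mathcal F_r\bar{\mathcal F}_r\equiv r\pmod{I_r}.\tag{4}$$

**Lemma 3.** For $p\in\mathcal P$ there are an integer $\beta_p=(\log p)^{O(1)}$ and a $G_p$-linear map on $(G_p^p)^{\beta_p}$ with two properties:

* it is congruent modulo $I_p$ to the direct sum of $\beta_p$ copies of $\mathcal F_p$;
* it is a product of $(\log p)^{O(1)}$ layers on its $\beta_pp^2$ coordinates.

*Proof.* **A shallow circuit.** We use Bluestein's identity [Bl], in the form

$$aj=\tbinom a2+\tbinom{j+1}2-\tbinom{a-j}2.\tag{5}$$

Since $p$ is odd, it shows that $\mathcal F_p$ is, up to permutations, multiplication by a fixed element of $\mathbb Z[u,w]/(u^p-1,w^p-1)$ with coefficients $0$ and $1$. Kronecker substitution turns this into a univariate product of length $O(p^2)$.

The algorithm of [CK] computes that product by a bilinear circuit of additions, subtractions and multiplications, of size $p^2(\log p)^{O(1)}$. It consists of $O(\log\log p)$ nested rounds of FFTs and a final linear combination with coefficients of size $p^{O(1)}$. Its depth is therefore $(\log p)^{O(1)}$.

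With one argument fixed, each product gate multiplies by an integer of $(\log p)^{O(1)}$ bits. Replace it by doublings and additions. Insert trees of copy gates so that fan-out is at most two and the outputs are distinct gates. We obtain a linear circuit for $\mathcal F_p$ with coefficients $\pm1$, with $\sigma=p^2(\log p)^{O(1)}$ gates and depth $(\log p)^{O(1)}$.

**Borrowed workspace.** We perform $y\mathrel{+}=\mathcal F_px$ using one scratch coordinate per gate. The initial scratch contents $w$ are arbitrary.

Go through the gates in order of depth. To each gate's coordinate add the coordinates of its predecessors, with their signs. The output coordinates then hold $\mathcal F_px+Nw$ for a fixed matrix $N$. Add them to $y$ and undo the sweep. Repeat with the edges from the inputs omitted, this time subtracting from $y$.

The net effect is exactly $y\mathrel{+}=\mathcal F_px$, and the scratch is restored. The edges entering the gates of one depth form a bipartite graph of maximum degree two, so they split into two matchings. Hence there are $(\log p)^{O(1)}$ rounds, each of at most $\sigma$ disjoint updates.

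**The transform.** Let $\beta_p$ be the least even integer with $(\beta_p-2)p^2\ge3\sigma$. Then each of these rounds is a layer. Group the $\beta_p$ vectors into pairs $(x,y)$. Treat the pairs one at a time, borrowing the other vectors as scratch. Perform

$$y\mathrel{+}=\mathcal F_px,\qquad x\mathrel{-}=p^{-1}\bar{\mathcal F}_py,\qquad y\mathrel{+}=\mathcal F_px.$$

The middle update is a monomial conjugate of the first. By (4), the result is congruent to $(-p^{-1}\bar{\mathcal F}_py,\ \mathcal F_px)$. A $G_p$-linear monomial map turns this into $(\mathcal F_px,\mathcal F_py)$. ∎

**Lemma 4.** If every prime factor of $r$ is at most $(\log r)^5$, then $\mathcal F_r$ can be computed modulo $I_r$ by a linear circuit of size $O(r^2(\log r)^\tau)$.

*Proof.* We may assume $r$ is large. Its number $d$ of prime factors satisfies $\log r/(5\log\log r)\le d\le\log_2r$. Split these primes into two sets, of sizes $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$. We apply the factors $\mathcal F_p$ for one set, then for the other.

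Let $S$ be one of the sets, with product $r_S$. We must compute $(r/r_S)^2$ independent instances of $\bigotimes_{p\in S}\mathcal F_p$. The Kronecker product of the maps of Lemma 3 computes $B=\prod_{p\in S}\beta_p$ instances at once, modulo the $e_p$ with $p\in S$. For large $r$,

$$B\le(\log d)^{O(d)}\le\lfloor d/2\rfloor!\le r/r_S.$$

So padding the number of instances to a multiple of $B$ at most doubles it.

Pad the products in Lemma 3 with identity layers to a common length $(\log\log r)^{O(1)}$. By (3), the cost per entry is $d^\theta(\log\log r)^{O(1)}=O((\log r)^\tau)$. The exact maps are $G_r$-linear, so errors in $I_r$ from the first set remain in $I_r$ after the second. ∎

### 3.3 A tower with summable losses

**Lemma 5.** For every $\eta>0$ there are squarefree products $r_0\mid r_1\mid r_2\mid\cdots$ of primes in $\mathcal P$ such that, with $L_j=\log r_j$ and $\epsilon_j=(\log L_j)^{-2}$:

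1. $(1-\epsilon_j)r_j^2/2\le r_{j+1}\le r_j^2/2$;
2. $L_j=\Theta(2^j)$, and hence $\sum\epsilon_j<\infty$;
3. for large $j$, all prime factors of $r_j$ are at most $L_j^5$;
4. $\sum_{p\mid r_j}1/p\le\eta$ for all $j$.

*Proof.* Let $r_0$ be a sufficiently large prime in $\mathcal P$. Given $r_j$, put $X=L_j^2$ and $y=r_j/2$. While $y>2X^2$, choose an unused prime of $\mathcal P$ in $(X,2X]$ and divide $y$ by it. This ends with $X<y\le2X^2$. Choose one more unused prime of $\mathcal P$ in $[(1-\epsilon_j)y,y]$. Let $r_{j+1}$ be $r_j$ times the chosen primes.

These choices are possible. The prime number theorem modulo 4, with error term $O(x/\log^4x)$, puts $\Omega(L_j^2/\log^3L_j)$ primes of $\mathcal P$ in each interval. At most $2\log_2r_j$ primes have been used.

Property 1 holds by construction. It gives $2L_j-2\le L_{j+1}\le2L_j$, and so property 2. The new primes lie in $[L_j^2/2,\,2L_j^4]$, which gives property 3. There are at most $2L_j$ of them, so their reciprocals sum to at most $4/L_j$. Since $L_j\ge2^j(L_0-2)$, property 4 holds for large $r_0$. ∎

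**Proposition 6.** There is a bilinear circuit of size $O(r_j\log r_j)$ that, given $a,b\in G_{r_j}$, outputs an element congruent to $ab$ modulo $I_{r_j}$.

*Proof.* Let $T_j$ be the least size of such a circuit. Put $r=r_j$ and $c=r_{j+1}/r_j$. Since $r$ and $c$ are coprime, a permutation of monomials identifies $G_{rc}$ with $G_r[w]/(w^c-1)$. Here the generator of $G_r$ is $u^c$, and $w=u^r$. Under this identification $I_r\subseteq I_{rc}$.

View $a,b$ as polynomials in $w$ of degree less than $c$. Their product has degree less than $2c\le r$. Evaluate both with $\mathcal F_r$, multiply the $r$ pairs of values modulo $I_r$, interpolate with $r^{-1}\bar{\mathcal F}_r$, and reduce modulo $w^c-1$. By (4), the result is correct modulo $I_{rc}$. For large $j$, Lemma 4 gives

$$T_{j+1}\le r_jT_j+O(r_j^2L_j^\tau).$$

Put $t_j=T_j/(2^jr_j)$. By Lemma 5,

$$t_{j+1}\le(1-\epsilon_j)^{-1}\bigl(t_j+O(2^{-(1-\tau)j})\bigr).$$

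Both $\sum\epsilon_j$ and $\sum2^{-(1-\tau)j}$ converge, so $t_j$ is bounded. ∎

With $\tau=1$, the last recurrence would give only $t_j=O(j)$. This is the classical factor $\log\log n$.

### 3.4 Exact products of every length

Let $\mathsf M(n)$ be the least size of a bilinear circuit over $\Lambda$ for polynomial products of length $n$. Let $\mathsf Z(r)$ be the same quantity for exact products in $G_r$.

**Removing the ideal.** Let $r=r_j$, and start with $h\equiv ab\pmod{I_r}$ from Proposition 6. For $p\mid r$ we have $e_p(u^{r/p}-1)=0$. So $e_pab$ is determined by $ab\bmod(u^{r/p}-1)$, and the update $h\leftarrow h+e_p(ab-h)$ costs $\mathsf M(r/p)+O(r)$.

This update multiplies the error $h-ab$ by $1-e_p$. Since $\prod_p(1-e_p)$ annihilates $I_r$, performing it for every $p\mid r$ makes $h$ exact. Thus

$$\mathsf Z(r)\le O(r\log r)+\sum_{p\mid r}\mathsf M(r/p).\tag{6}$$

**One Schönhage–Strassen step.** Let $n$ be large, and let $100\sqrt n\le r\le10^4n$. Let $t$ be the largest power of $\ell$ with $t\le r/2$. Let $R$ be $\Lambda[u]$ modulo the $t$th cyclotomic polynomial, whose degree is at least $t/2$.

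Cut the inputs into chunks of length $\lfloor t/4\rfloor$, viewed as elements of $R$. Products of chunks do not wrap around in $R$. The required product is therefore obtained from a cyclic convolution over $R$ of length $t'=O(n/r)$, where $t'\le t$ is a power of $\ell$.

A power of $u$ is a principal $t'$th root of unity in $R$, and multiplication by any power of $u$ costs $O(t)$. So the ordinary FFT costs $O(n\log n)$. Each of the $t'$ pointwise products is obtained from one product in $G_r$. Hence

$$\mathsf M(n)\le C_1\frac nr\,\mathsf Z(r)+C_1n\log n,\tag{7}$$

with $C_1$ an absolute constant.

**Conclusion over $\Lambda$.** Apply Lemma 5 with $\eta=\min(10^{-5},1/(2C_1))$. For large $n$, let $r$ be the least $r_j\ge100\sqrt n$. Then $r\le10^4n$, and $r/p<n$ for every $p\mid r$. By (6) and (7),

$$\mathsf M(n)\le C_2\,n\log n+C_1\frac nr\sum_{p\mid r}\mathsf M(r/p).$$

Suppose $\mathsf M(n')\le An'\log(2n')$ for all $n'<n$. Then the last term is at most $\tfrac12An\log(2n)$. For a sufficiently large constant $A$, induction gives $\mathsf M(n)\le An\log(2n)$ for all $n$.

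**Descent to $\mathbb Z$.** Let $D$ be the least common denominator of the coefficients in the circuit. Replace the value $g$ of each gate by $D^{\nu(g)}g$, where $\nu$ is defined as follows:

* at an input, $\nu=0$;
* at a linear gate, $\nu$ is one more than the maximum over its predecessors;
* at a product gate, $\nu$ is the sum over its predecessors.

All coefficients become integers. After rescaling the outputs, we have an integer circuit for $D^\nu ab$, with $\nu=O(n\log n)$. The values of $D$ for $\ell=2$ and $\ell=3$ are coprime. As in [CK], a Bézout combination of the two outputs gives $ab$. This proves the first assertion of Theorem A.

**Generating the constants.** The coefficients of our circuits over $\Lambda$ have $n^{O(1)}$ bits. Indeed, the only ones that are not fixed come from products of $O(\log n)$ factors, each a fixed element of $\mathcal O$ or a number $p^{\pm1}$ with $p\le 10^4n$. So all the integer coefficients can be generated from $1$ with $O(n^c)$ additions and subtractions, for an absolute $c\geq1$.

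For inputs of length $N$, first run a bounded number of rounds of [CK]. At cost $O(N\log N)$, they reduce the problem to $O(N/n)$ products of a length $n\le N^{1/c}$. Generate the constants for length $n$ once, and use our circuit for all these products. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

Let $p$ now denote the characteristic. Kronecker substitution reduces the problem over $\mathbb F_q$ to the problem over $\mathbb F_p$, with constant overhead. We use the network for $(\mathbb F_p,\mathbb Q)$. All constants may depend on $p$. Let $n$ be large, and put $L=\lceil\log_2n\rceil$.

### 4.1 Moving data

Our arrays have $O(L)$ axes and $O(n)$ entries, stored in lexicographic order. Each entry is a record of $\lambda\ge L^3$ symbols of $\mathbb F_p$. The *cost* of an operation is its running time divided by the number of symbols in the array. Index arithmetic taking $O(L^3)$ steps per record thus has cost $O(1)$.

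The following operations have cost $O(1)$; compare [O1, §2].

* **(a)** Splitting an axis, merging adjacent axes, and padding or truncating an axis within a bounded factor.
* **(b)** Moving an axis of bounded length, or applying a fixed matrix over $\mathbb F_p$ along it. Distribute the entries among a bounded number of tapes and merge.
* **(c)** The index substitution $y\leftarrow y+cx\pmod t$, where $y$ indexes an axis of length $t$ and $x$ indexes an *earlier* axis. This rotates contiguous blocks.
* **(d)** The substitution $y\leftarrow cy\pmod t$, for a fixed rational $c$ with numerator and denominator prime to $t$. For a positive integer $c$, this map increases on each of $c$ intervals, so it is a merge of $c$ tapes. Its inverse is the corresponding split. Negation reverses the order of the blocks with $y\neq0$.

**Lemma 7.** Moving any axis to any position costs $O(L^\tau)$.

*Proof.* Fix a prime $b\nmid D_0$. Let $c(e)$ be the cost of exchanging two axes of length $b^e$, not necessarily adjacent.

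First consider axes $x_1,\dots,x_m,y_1,\dots,y_m$, in this order, each of length $t=b^f$. Let $\Phi(M)$ move the entry at $(x,y)$ to $(x+My,y)$. This is a homomorphism as required by Lemma 1.

By (1), the substitution $(x,y)\mapsto(g^{-1}x,hy)$ conjugates $\Phi(M)$ to $\Phi(\Pi)$. This substitution is lower triangular, so it costs $O(1)$ by (c) and (d). The map $\Phi(\Pi)$ consists of $\operatorname{rank}M$ updates $x_i\leftarrow x_i+y_j$. The identity

$$\begin{pmatrix}1&1\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}$$

shows that each update costs $c(f)+O(1)$. It also shows that exchanging $x$ with $y$ takes one application of $\Phi(I)$ and further cost $O(1)$.

Fix $\kappa$ with $\rho_0(1+Wb^{-2\kappa})\le\rho$, and write $e=mf+e_0$ with $\kappa\le e_0<\kappa+m$. Exchange the $e_0$ leading base-$b$ digits of the two axes by (b). These digits index $b^{2e_0}$ slices of the array. Pad their number to a multiple of $W$ and use them, $W$ at a time, as the registers in Lemma 1.

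During a recursive call the idle slices wait on a stack tape, so a fixed number of tapes suffices. We obtain $c(e)\le\rho\,c(f)+O(1)$, and hence $c(e)=O(e^\theta)$.

To move an axis, merge the axes it must pass, and pad both lengths to powers of $b$. We must turn a string $XY$ of $O(L)$ digit positions into $YX$.

Suppose the shorter string has $u\ge\sqrt L$ digits. Exchange it with the $u$ adjacent digits of the longer string. Those digits are then in their final place, and a smaller problem of the same form remains. This costs $O(u^\theta)=O(uL^{(\theta-1)/2})$, so all such steps together cost $O(L^\tau)$. Once the shorter string has fewer than $\sqrt L$ digits, move them one at a time by (b). ∎

### 4.2 Coprime lengths that are almost equal

Let $k=2m^j$ be the largest number of this form that is at most $L^{(1-\tau)/2}$. Then $k=\Theta(L^{(1-\theta)/4})$ and $k\le L^{1/4}$.

We use a theorem of Adleman, Pomerance and Rumely ([APR, Theorem 3]; see [HHL, Lemma 4.2]). For large $X$ there is an integer $\lambda_0\le(\log X)^{O(\log\log\log X)}$ such that the primes $\pi$ with $\pi-1\mid\lambda_0$ have product at least $X$.

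Take $X=\exp(L^4)$. Then $\log\lambda_0\le(\log L)^2$, and there are $\Omega(L^4/\log^2L)$ such primes. In particular, $\lambda_0$ is even and at least $L^3$.

These primes lie in $[2,\lambda_0+1]$, which is covered by $O(L\log^2L)$ intervals $[y,(1+1/L)y]$ with $y\ge2$. So one such interval contains at least $L$ of these primes that do not divide $D_0$. We may take $y$ to be the least of them. Exhaustive search finds a suitable $\lambda_0$ and these primes in time $n^{o(1)}$.

Let $\nu$ be the largest integer with $y^{2k\nu}\le n/\lambda_0$. Then $2k\nu\le L$. Let $s_1,\dots,s_{2k}$ be products of disjoint sets of $\nu$ of our primes. Put $N=\prod s_i$ and $t=\max s_i$. The $s_i$ are pairwise coprime, $t$ is admissible, and

$$\prod_i\frac t{s_i}\le\Bigl(1+\frac1L\Bigr)^{2k\nu}<3,\qquad \frac n{\lambda_0y^{2k}}<N<\frac{3n}{\lambda_0},\qquad\log t=O(L/k).\tag{8}$$

Let $\lambda$ be the least multiple of $\lambda_0$ with $\lambda N\ge8n$. Then $\lambda N=O(n)$ and $\log\lambda=O(k\log^2L)$. By Fermat's little theorem, $N\mid p^\lambda-1$. The field $K=\mathbb F_{p^\lambda}$, in a polynomial basis, and a primitive $N$th root of unity $\mu\in K$ can be constructed deterministically in time $\lambda^{O(1)}$ [HHL, Lemmas 3.1 and 3.3].

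Cut the inputs into chunks of $\lambda/2$ coefficients, viewed as elements of $K$. Products of chunks have degree less than $\lambda$, and each input has at most $N/2$ chunks. So it suffices to compute one cyclic convolution of length $N$ over $K$.

By [SS, Sch], multiplication in $K$ takes $O(\log\lambda\log\log\lambda)=O(L^\tau)$ steps per symbol. Hence each of the following *primitive* operations costs $O(L^\tau)$:

* moving an axis, or any of (a)–(d), now with the axes in any order;
* multiplying entries by scalars in $K$, or pairs of entries along an axis of length two by $2\times2$ matrices over $K$, where the multiplier depends on at most two indices, each of range at most $t$.

For the second kind, move the relevant axes to the end and repeatedly scan a table. All the tables used below are computed in time $(t\lambda)^{O(1)}=n^{o(1)}$.

Put $\delta=(1-\theta)^2/5$. Then $O(k)$ primitives cost $O(L^{1-\delta})$ in total.

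### 4.3 Equal lengths

**Lemma 8.** Applying $F_t^{\otimes k}$ or its inverse to a batch of arrays over $K$, whose number is divisible by $W^j$, costs $O(L^{1-\delta})$.

*Proof.* Let $c_i$ be the cost of $C^{\otimes m^i}$ on batches of size divisible by $W^i$. Identity (5) and Kronecker substitution reduce $F_t$ to a polynomial product of length $O(t\lambda)$ over $\mathbb F_p$ and $O(t)$ operations in $K$. By (2) and [SS, Sch], $c_0=O((L/k)\log L)$.

For $i\ge1$, split the batch into $W$ registers and use (★) with $f=m^{i-1}$. Before each recursive call, move its $2f$ axes to the end and merge the others into the batch index. The new batch size is divisible by $W^{i-1}$. Idle registers again wait on a stack. Thus $c_i\le\rho\,c_{i-1}+O(m^iL^\tau)$. Since $\rho=m^\theta<m$,

$$c_j=O\bigl(k^{\theta-1}L\log L+kL^\tau\bigr)=O(L^{1-\delta}).$$

By (2), $F_t^{\otimes k}$ and its inverse differ from $C^{\otimes k/2}$ by $O(k)$ primitives. ∎

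### 4.4 Changing the length exactly

The usual conversion of a transform of length $s$ into transforms of another length doubles the axis. On $k$ axes this would lose a factor $2^k$. The next lemma needs only $s\le t$.

Call a map on $K^t\oplus K^t$ *local* if it acts on each pair $(x_a,y_a)$ by a $2\times2$ matrix depending on $a$.

**Lemma 9.** For each $s\in\{s_1,\dots,s_{2k}\}$ there are local maps $X_0,\dots,X_{48}$ with the following property. Put $\mathbf F=F_t\oplus F_t$. Then

$$X_{48}\,\mathbf F^{-1}X_{47}\,\mathbf F\cdots X_2\,\mathbf F^{-1}X_1\,\mathbf F\,X_0$$

sends $(x,y)$ to $(-F_s^{-1}y,\ F_sx)$ for all $x,y\in K^s$, where $K^s\subseteq K^t$ by zero padding.

*Proof.* Let $A$ be $F_s$ or $-F_s^{-1}$, extended by zeros to a $t\times t$ matrix. By (5), $A=DTD'$, where $D,D'$ are diagonal and $T=(T_{a-b})$ is a $t\times t$ Toeplitz matrix.

Put $\Delta=\operatorname{diag}(\mu^a)$. Since $\mu^t\ne1$, for each $0\le e<t$ we can solve

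$$c_e+\mu^{-e}c'_e=T_e,\qquad c_e+\mu^{t-e}c'_e=T_{e-t},$$

where we set $T_{-t}=0$. This says that $T=\Gamma+\Delta^{-1}\Gamma'\Delta$, where $\Gamma,\Gamma'$ are the circulant matrices with first columns $c,c'$.

Circulants are diagonalised by $F_t$. Since $|K|>2$, each of $D,D'$ is a sum of two invertible diagonal matrices. Hence $A$ is a sum of eight terms $UF_t^{-1}ZF_tU'$, with $U,Z,U'$ diagonal and $U,U'$ invertible.

For one such term, the update $y\mathrel{+}=UF_t^{-1}ZF_tU'x$ is performed in place as follows.

1. Apply $U'$ to $x$ and $U^{-1}$ to $y$.
2. Apply $\mathbf F$.
3. Perform $y\mathrel{+}=Zx$.
4. Apply $\mathbf F^{-1}$.
5. Apply $U'^{-1}$ to $x$ and $U$ to $y$.

Steps 1, 3 and 5 are local. So $y\mathrel{+}=Ax$ takes sixteen transforms, and so does $x\mathrel{+}=Ay$. Now perform $y\mathrel{+}=F_sx$, then $x\mathrel{-}=F_s^{-1}y$, then $y\mathrel{+}=F_sx$, and merge adjacent local maps. ∎

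Since $F_s^{-1}$ is $s^{-1}F_s$ followed by negation of the index, $O(1)$ further primitives turn the truncated output into $(F_sx,F_sy)$. (Negating the index in only one of the two halves is done by (b) and (d).)

### 4.5 The convolution

For coprime $s,s'$, write an index modulo $ss'$ as $i=a+sb$ with $0\le a<s$. Move the axis $a$ before the axis $b$, and substitute $b\leftarrow b+s^{-1}a\pmod{s'}$. This realises the group isomorphism

$$i\mapsto(i\bmod s,\ s^{-1}i\bmod s').$$

So $O(k)$ primitives turn our convolution into one on $\prod_i\mathbb Z/s_i$, and $O(k)$ more convert the result back. That convolution needs three applications of $\bigotimes_{i\le2k}F_{s_i}$, together with $N$ products in $K$ and $O(k)$ primitives.

To apply the first $k$ factors, merge the other $k$ axes into a batch index. By (8), its range is $n^{1/2-o(1)}$, whereas $2^kW^j=n^{o(1)}$. Pad it to a multiple of $2^kW^j$, and split off $k$ axes of length two. The task is now to apply

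$$\bigotimes_{i\le k}\,(F_{s_i}\oplus F_{s_i})$$

to a batch of size divisible by $W^j$.

Pad each of the $k$ axes from $s_i$ to $t$. By (8), the array still has $O(n)$ symbols. The products in Lemma 9 have the same shape for every $i$. Their Kronecker product therefore consists of 48 applications of $(F_t^{\pm1})^{\otimes k}$ and $49k$ local maps, each of which is a primitive. Truncation and the final corrections take $O(k)$ more primitives. By Lemma 8, the total cost is $O(L^{1-\delta})$.

The other $k$ factors are handled in the same way. Every array has $O(n)$ symbols, and the precomputation takes time $n^{o(1)}$. The running time is $O(n(\log n)^{1-\delta})$, which proves Theorem B. ∎
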